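\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\B}{\{0,1\}}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{\lvert #1\rangle}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\score}{score}

\begin{document}
\title{Quantum algorithms can be exponentially shallower\\ on total functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $T$-query quantum algorithm for a total Boolean function can be simulated classically with $\mathrm{poly}(T)$ queries. We show that no such simulation can preserve the number of rounds of queries, even approximately. We construct a total function with a $T$-query quantum algorithm that uses $O(\log T)$ rounds, while every randomized algorithm with $\mathrm{poly}(T)$ queries needs $T^{\Omega(1)}$ rounds. We also determine the cost of keeping the number of rounds at $r$: for large $T$, it is $T^{\Theta(r)}$ classical queries. The same results hold for deterministic simulation of randomized algorithms.
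\end{abstract}

\section{Introduction}

We use the standard query models, which are surveyed in \cite{BdW02}. An algorithm uses $r$ \emph{rounds} if it makes its queries in $r$ parallel batches. Query counts are totals over all rounds, and randomized and quantum algorithms may err with probability $1/3$.

For total functions, deterministic, randomized and quantum query complexity are polynomially related \cite{Nis91,BBC+01}. The simulations behind this fact are highly sequential, and it is natural to ask for a parallel version. Jeffery, Magniez, and de Wolf \cite{JMW17} conjectured that the classical and quantum numbers of rounds are polynomially related when both sides make $p$ queries per round. Carolan, Gilani, and Vempati \cite{CGV25} refuted this, but their gap disappears once the classical algorithm may make $\mathrm{poly}(p)$ queries per round. This left open whether $T$ quantum queries in $r$ rounds can always be replaced by $\mathrm{poly}(T)$ classical queries in $\mathrm{poly}(r,\log T)$ rounds. We show that they cannot.

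\begin{theorem}\label{thm:main}
There is a constant $C$ such that for all $r\ge C$ the following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item If $T\ge r^{C}$, some total Boolean function has a $T$-query, $r$-round quantum algorithm, while every randomized algorithm for it needs $T^{\Omega(\log r)}$ queries or $T^{\Omega(1)}$ rounds.
\item If $T\ge r^{Cr}$, some total Boolean function has a $T$-query, $r$-round quantum algorithm, while every randomized algorithm for it needs $T^{\Omega(r)}$ queries or $T^{\Omega(1/r)}$ rounds.
\end{enumerate}
\end{theorem}

All implied constants are absolute. Taking $r=\lceil\log T\rceil$ in (a) gives the exponential gap stated in the abstract. A restriction of the same function separates the two classical models.

\begin{theorem}\label{thm:rand}
Theorem \ref{thm:main} also holds with ``randomized'' in place of ``quantum'' and ``deterministic'' in place of ``randomized.''
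\end{theorem}

In both theorems, the query bound in (b) is optimal up to the constant in the exponent.

\begin{theorem}\label{thm:sim}
Let $T\ge2$. A total Boolean function with a $T$-query, $r$-round quantum algorithm has an $r$-round deterministic algorithm with $T^{O(r)}$ queries.
\end{theorem}

\section{Function and lower bound}\label{sec:function}

Picture a treasure hunt that runs from day $0$ to day $L$. Every day there is a clue at every location, and the clue at the hunter's location says where to go the next day. On the last day she either finds the treasure or does not. So far this is pointer chasing, which takes one round per day.

To keep the treasure, the hunter must also pass many inspections. An inspection has two enormous ledgers, with one sign written on each page, and a schedule of days $t_0<t_1<\dots<t_J$. On day $t_0$, the hunter's trail so far is hashed to a target sign. On each later day of the schedule, her trail so far is hashed to one more digit of a page number, and her clues supply one more digit of a key. The inspector opens the first ledger at that page and the second at that page shifted by the key. The hunter passes if the two signs multiply to the target.

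The inspections help an algorithm that only needs to recognize successful hunts. With a random target and a random page, an inspection is passed with probability exactly $1/2$, whatever the ledgers say. With the true target and page, it is passed with probability $1$. So on some day of the schedule, the true hash value is noticeably better than a random one. An algorithm that can tell good hash values from bad ones can therefore predict the trail up to that day. A quantum algorithm can do this without knowing the rest of the key, and a classical algorithm cannot.

\paragraph{Formal definition.}
The parameters are integers $J\ge1$ and $k,L\ge2$, and a nonempty family $\cT$ of \emph{schedules} $\tau=(t_0,\dots,t_J)$, where $1\le t_0<\dots<t_J\le L$. A \emph{digit} is an element of $\Sigma=\B^k$. For $e\in\Sigma$, let $\sgn(e)$ be $+1$ if the first bit of $e$ is $0$ and $-1$ otherwise. Locations, pages and keys are elements of $G=\Sigma^J=\B^n$, where $n=Jk$. Set
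\[
\eps=\frac1{2(J+1)},\qquad m=\frac{12nL}{\eps^2}.
\]
We fix functions $h_1,\dots,h_m:\bigcup_{t=1}^L G^t\to\Sigma$, to be chosen in Lemma \ref{lem:hash}. They are part of the definition of the function and cost no queries to evaluate.

The input is $(X,Y,Z)$, written in binary. For each day $0\le t<L$ and location $u\in G$, the \emph{clue} $X(t,u)$ consists of a location and one digit for each $\tau\in\cT$. The clues $X(L,u)$ of the last day are single bits. For each $\tau\in\cT$ and $c\in[m]$ there are two \emph{ledgers} $Y_{\tau,c},Z_{\tau,c}:G\to\{\pm1\}$.

Let $u_0=0^n$, and for $t\in[L]$ let $u_t$ be the location in $X(t-1,u_{t-1})$. The \emph{trail} up to day $t$ is $\pi_t=(u_1,\dots,u_t)$, and the clues $X(t,u_t)$ are the \emph{trail clues}. The \emph{key} of $\tau$ is $a_\tau=(a_1,\dots,a_J)\in G$, where $a_j$ is the digit for $\tau$ in the trail clue of day $t_j-1$. The \emph{target} and \emph{page} of inspection $(\tau,c)$ are
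\[
b_{\tau,c}=\sgn\bigl(h_c(\pi_{t_0})\bigr),\qquad p_{\tau,c}=\bigl(h_c(\pi_{t_1}),\dots,h_c(\pi_{t_J})\bigr).
\]
We define $f(X,Y,Z)=1$ exactly when both of the following hold:
\begin{enumerate}[nosep]
\item The treasure is found: $X(L,u_L)=1$.
\item Every inspection is passed: $Y_{\tau,c}(p_{\tau,c})\,Z_{\tau,c}(p_{\tau,c}\oplus a_\tau)=b_{\tau,c}$ for all $\tau\in\cT$ and $c\in[m]$.
\end{enumerate}
Every input determines a trail, so $f$ is total. A deterministic algorithm computes $f$ in $L+2$ rounds by following the trail and then reading $2m|\cT|$ signs. Saving even two of these rounds is expensive, for any choice of the $h_c$.

\begin{lemma}\label{lem:lower}
Randomized algorithms must follow the trail: any that computes $f$ in at most $L$ rounds makes at least $2^{n/2}/3$ queries.
\end{lemma}

\begin{proof}
We allow a query to return a whole clue. Choose $u_1,\dots,u_L$, the keys $a_\tau$, and the bit $X(L,u_L)$ independently and uniformly. Write them into the trail clues, and set all other bits of $X$ to $0$. Choose each $Y_{\tau,c}$ uniformly, and set $Z_{\tau,c}(p\oplus a_\tau)=b_{\tau,c}Y_{\tau,c}(p)$ for \emph{every} $p\in G$. We call these two ledger entries \emph{partners}. All inspections are passed, so $f=X(L,u_L)$. By averaging, it suffices to show that a deterministic algorithm with $L$ rounds and $q<2^{n/2}/3$ queries outputs this bit with probability less than $2/3$.

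We may sample the ledgers as they are queried. A new entry is a fresh uniform sign, unless its partner has already been sampled, in which case it is determined. Compare this real experiment with an \emph{ideal} one that differs in two ways. In round $i$, every clue of a day $t\ge i$ is reported as all zeros. Also in round $i$, every new ledger entry of a schedule with $t_0\ge i$ is a fresh uniform sign, regardless of its partner. Run with the same randomness, the two experiments give the same answers unless one of the following happens in the ideal one:
\begin{enumerate}[label=(E\arabic*),nosep]
\item For some $t$, the trail clue of day $t$ is queried during the first $t$ rounds.
\item For some $\tau$, two partners in the ledgers of $\tau$ are both queried during the first $t_0$ rounds.
\end{enumerate}

In the ideal experiment, the answers in the first $i$ rounds depend only on $u_1,\dots,u_i$, on the keys of schedules with $t_0<i$, and on the fresh signs. Indeed, the only trail clues revealed are those of days before $i$, and a key digit in such a clue has $t_0<t_j\le i$. Hence the queries of the first $t$ rounds are independent of $u_t$, and (E1) has probability at most $q/2^n$. Likewise, the queries of the first $t_0$ rounds are independent of $a_\tau$. There are at most $q^2/4$ pairs consisting of a query to $Y$ and a query to $Z$, so (E2) has probability at most $q^2/(4\cdot2^n)$.

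Finally, all $L$ rounds of the ideal experiment are independent of $X(L,u_L)$. The real success probability is therefore at most $1/2+(q+q^2/4)/2^n\le 1/2+5/36<2/3$.
\end{proof}

\section{Quantum algorithm}\label{sec:quantum}

Each schedule will let us skip one of the intervals $[t_{j-1},t_j]$, where $0\le j\le J$ and $t_{-1}=0$. The input decides which one, so we need many schedules. Call $\cT$ \emph{$M$-covering} if for all integers $0=\ell_0<\ell_1<\dots<\ell_M\le L$, there is a schedule in $\cT$ each of whose $J+1$ intervals $[t_{j-1},t_j]$ contains two consecutive terms $\ell_{i-1},\ell_i$.

\begin{lemma}\label{lem:quantum}
A quantum algorithm can skip ahead: if $\cT$ is $M$-covering, then $f$ can be computed in $2M+1$ rounds with $O(M|\cT|^2Ln^4 4^k)$ quantum queries.
\end{lemma}

The algorithm runs $M$ phases of two rounds each, followed by one round of inspections. The first round of a phase takes a small sketch of the ledgers, from which we compute a shortlist of possible trails. The second round tests all of these trails at once. We begin with the two facts that make the shortlists useful.

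Fix an input and a schedule $\tau$, and drop the subscript $\tau$. Write $d_{c,j}=h_c(\pi_{t_j})$ for $0\le j\le J$. Define $g_c:\Sigma^{J+1}=\Sigma\times G\to\{\pm1\}$ by $g_c(e,p)=\sgn(e)\,Y_c(p)\,Z_c(p\oplus a)$, so that inspection $c$ is passed exactly when $g_c(d_{c,0},\dots,d_{c,J})=1$. For $e\in\Sigma$, let
\[
V_{c,j}(e)=\E_{w\in\Sigma^{J-j}}\,g_c(d_{c,0},\dots,d_{c,j-1},e,w),
\qquad
\Delta_j=\frac1m\sum_{c=1}^m\Bigl(V_{c,j}(d_{c,j})-\E_{e\in\Sigma}V_{c,j}(e)\Bigr).
\]
Here and below, expectations over sets are uniform. Call level $j$ \emph{good} for $\tau$ if $\Delta_j\ge2\eps$.

\begin{lemma}\label{lem:good}
On a $1$-input, every schedule has a good level.
\end{lemma}

\begin{proof}
For $j\ge1$ we have $\E_eV_{c,j}(e)=V_{c,j-1}(d_{c,j-1})$. Also $\E_eV_{c,0}(e)=0$ because $\sgn$ is balanced, and $V_{c,J}(d_{c,J})=1$ because the inspection is passed. So the sum $\Delta_0+\dots+\Delta_J$ telescopes to $1$, and some term is at least $1/(J+1)=2\eps$.
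\end{proof}

A \emph{sketch} $S$ is any table that assigns a sign $s$ and a string $\xi\in G$ to each triple $(c,e,e')\in[m]\times\Sigma\times\Sigma$. For $a'\in G$, write $S_c(e,e',a')=s\,(-1)^{\xi\cdot a'}$, where $(s,\xi)$ is the entry for $(c,e,e')$. For $\pi\in\bigcup_{t=1}^LG^t$, let
\[
\score_S(\pi,e',a')=\frac1m\sum_{c=1}^m\Bigl(S_c(h_c(\pi),e',a')-\E_{e\in\Sigma}S_c(e,e',a')\Bigr).
\]
The \emph{shortlist} of $S$ is the set of all $\pi$ such that $\score_S(\pi,e',a')\ge\eps$ for some $e'$ and $a'$. Here $a'$ plays the role of a guess for the key, and $e'$ of a guess for its next digit. Although we try all $2^n$ keys, the shortlist stays small.

\begin{lemma}\label{lem:hash}
For a suitable choice of $h_1,\dots,h_m$, every shortlist is short: it has fewer than $\Lambda=12n4^k/\eps^2$ members.
\end{lemma}

\begin{proof}
Choose all values of all the $h_c$ independently and uniformly. Fix a sketch and $\Lambda$ triples $(\pi,e',a')$ with distinct $\pi$. The sum of their scores, multiplied by $m$, is a sum of $\Lambda m$ independent random variables. Each has mean $0$ and lies in an interval of length $2$. By Hoeffding's inequality, the probability that all $\Lambda$ scores are at least $\eps$ is at most
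\[
\exp(-\eps^2\Lambda m/2)=\exp(-3n4^km-3nL\Lambda).
\]
There are $2^{(n+1)4^km}\le2^{2n4^km}$ sketches, and at most $2^{nL+1+k+n}\le2^{3nL}$ choices for each triple. The union bound over all of these is less than $1$.
\end{proof}

We now prove Lemma \ref{lem:quantum}. The algorithm maintains a counter $\ell$, initially $0$, such that it has read the trail clues of days $0,\dots,\ell-1$. It therefore knows $\pi_t$ for $t\le\ell$, and every key digit $a_j$ with $t_j\le\ell$. Once $\ell=L+1$, it skips the remaining phases.

\paragraph{First round of a phase: sketching the ledgers.}
We do the following in parallel for every schedule $\tau$ with $t_J>\ell$. Let $j$ be the least index with $t_j>\ell$. For each triple $(c,e,e')$, define $y,z:\Sigma^{J-j}\to\{\pm1\}$ as follows. If $j=0$, let $y=\sgn(e)Y_c$ and $z=Z_c$. If $j\ge1$, let
\begin{align*}
y(w)&=\sgn(d_{c,0})\,Y_c(d_{c,1},\dots,d_{c,j-1},\,e,\,w),\\
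z(w)&=Z_c(d_{c,1}\oplus a_1,\dots,d_{c,j-1}\oplus a_{j-1},\,e\oplus e',\,w).
\end{align*}
These formulas use only digits that we already know. Put $a_0=0^k$ and $a_{>j}=(a_{j+1},\dots,a_J)$. When $e'=a_j$, we have
\begin{equation}\label{eq:corr}
V_{c,j}(e)=\E_w\,y(w)\,z(w\oplus a_{>j}).
\end{equation}

We do not know $a_{>j}$, but Fourier sampling estimates this correlation for all shifts at once. With one query, prepare the state proportional to $\sum_w\bigl(y(w)\ket{0,w}+z(w)\ket{1,w}\bigr)$. Apply a Hadamard gate to every qubit and measure. The outcome $(\beta,\xi)$ has probability $(\hat y(\xi)+(-1)^\beta\hat z(\xi))^2/4$, where $\hat y(\xi)=\E_wy(w)(-1)^{\xi\cdot w}$. Hence
\begin{equation}\label{eq:fourier}
\E\bigl[(-1)^{\beta+\xi\cdot a_{>j}}\bigr]=\sum_\xi\hat y(\xi)\hat z(\xi)(-1)^{\xi\cdot a_{>j}}=\E_w\,y(w)\,z(w\oplus a_{>j}).
\end{equation}
In the entry for $(c,e,e')$, record the sign $(-1)^\beta$ and the string $\xi$ with $j$ zero digits prepended. This gives a sketch $S$ for $\tau$, using $m4^k$ parallel queries.

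By \eqref{eq:corr} and \eqref{eq:fourier}, $S_c(e,a_j,a)$ has mean $V_{c,j}(e)$. So $\score_S(\pi_{t_j},a_j,a)$ has mean $\Delta_j$, and it is an average of $m$ independent variables in $[-2,2]$. If level $j$ is good, Hoeffding's inequality shows that $\pi_{t_j}$ is on the shortlist except with probability $\exp(-\eps^2m/8)\le \exp(-3L)$. We call this exception a \emph{miss}.

\paragraph{Second round of a phase: testing the shortlists.}
For each sequence $(v_1,\dots,v_t)$ on any of the shortlists, read the clues $X(0,u_0),X(1,v_1),\dots,X(t,v_t)$. Also read $X(\ell,u_\ell)$. Then follow the trail from $u_0$ through the clues read so far, and increase $\ell$ as far as possible. This always increases $\ell$ by at least one. If $\pi_t$ was on a shortlist, then afterwards $\ell>t$.

\paragraph{Last round: running the inspections.}
If $\ell\le L$ after $M$ phases, output $0$. Otherwise we know the whole trail, all keys, and $X(L,u_L)$. Read the $2m|\cT|$ inspected signs and output the value of $f$.

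\paragraph{Correctness and cost.}
The algorithm never accepts a $0$-input, so consider a $1$-input. At most $L$ phases take sketches and $|\cT|\le2^L$, so the probability of any miss is at most $L2^L\exp(-3L)<1/3$. Suppose there is none. We claim that
\begin{equation}\label{eq:jump}
\text{if level $j$ is good for $\tau$, then a phase that starts with $\ell\ge t_{j-1}$ ends with $\ell>t_j$.}
\end{equation}
If the phase starts with $\ell\ge t_j$, this holds because $\ell$ increases. Otherwise $j$ is the level at which $\tau$ is sketched, and $\pi_{t_j}$ is on its shortlist.

Let $\ell_i$ be the counter after $i$ phases, and suppose that $\ell_M\le L$. Take the schedule that the covering property gives for $\ell_0<\dots<\ell_M$. By Lemma \ref{lem:good} it has a good level $j$, and for some $i$ we have $t_{j-1}\le\ell_{i-1}<\ell_i\le t_j$. This contradicts \eqref{eq:jump}. So the algorithm reaches the end of the trail and accepts.

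Each phase makes at most $|\cT|m4^k$ queries for its sketches. By Lemma \ref{lem:hash}, it then reads at most $|\cT|\Lambda(L+1)$ clues, each of at most $n+k|\cT|$ bits. Since $1/\eps=O(n)$, a phase costs $O(|\cT|^2Ln^44^k)$ queries, and this also bounds the last round. This proves Lemma \ref{lem:quantum}.

\medskip
It remains to choose the schedules and the parameters.

\begin{lemma}\label{lem:cover}
There are small covering families:
\begin{enumerate}[label=(\alph*),nosep]
\item If $L\ge4^{J+1}$ is a power of two, there is a $4^{J+1}$-covering family of size at most $L^2$.
\item If $L\ge J+1$, there is a $(J+1)$-covering family of size at most $L^{J+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (b), take all schedules. The schedule $(\ell_1,\dots,\ell_{J+1})$ has the required property.

For (a), a binary search for a day $v\in[L]$ discards $\log_2L$ disjoint intervals. Let $E(v)$ be the set of their right endpoints, and let $\cT$ consist of all $(J+1)$-element subsets of all the sets $E(v)$. Then $|\cT|\le L\cdot2^{\log_2L}=L^2$.

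Given $M=4^{J+1}$ points $\ell_1<\dots<\ell_M$, run the binary search that always keeps a half containing at least as many points as the other. Let it end at $v$. The number of remaining points falls from $M$ to $1$, and by at most a factor of two in each step. So at least $\log_2M=2J+2$ discarded intervals contain a point. List $2J+2$ of them from left to right, and let $t_j$ be the right endpoint of the $(2j+2)$-th. This schedule is in $\cT$. Each $[t_{j-1},t_j]$ contains two of the points, and hence two consecutive ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k=\lfloor(\log_2T)/4\rfloor$. For (a), let $J$ be the largest integer with $2\cdot4^{J+1}+1\le r$, and let $L=2^{\lfloor k/5\rfloor}$. For (b), let $J=\lfloor(r-3)/2\rfloor$ and $L=\lfloor2^{k/(2J+3)}\rfloor$. When $C$ is large enough, we have $1\le J\le k$, and the corresponding part of Lemma \ref{lem:cover} applies. In both cases $2M+1\le r$ and $|\cT|^2L\le2^k$.

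Lemma \ref{lem:quantum} gives a quantum algorithm with at most $r$ rounds and $O(rk^88^k)$ queries. Since $r\le T^{1/C}$, this is at most $16^k\le T$ for large $C$. By Lemma \ref{lem:lower}, a randomized algorithm needs more than $L$ rounds or at least $2^{Jk/2}/3=T^{\Omega(J)}$ queries. In (a) we have $J=\Omega(\log r)$ and $L=T^{\Omega(1)}$. In (b) we have $J=\Omega(r)$ and $L=T^{\Omega(1/r)}$.
\end{proof}

\section{Randomized algorithm}\label{sec:rand}

Let $f'$ be the total function obtained from $f$ by fixing every entry of $Y$ to $+1$. Theorem \ref{thm:rand} follows from the next two lemmas, with the parameters chosen above.

\begin{lemma}
Random sampling suffices for $f'$: it has a randomized algorithm with the round and query bounds of Lemma \ref{lem:quantum}.
\end{lemma}

\begin{proof}
The only quantum step was the sketch. Now $y$ is a known constant sign, so the right side of \eqref{eq:corr} equals $y\cdot\E_wz(w)$. Query $z$ at a uniformly random $w$, and record the sign $y\cdot z(w)$ and the string $\xi=0^n$. Again the entries are independent and $S_c(e,a_j,a)$ has mean $V_{c,j}(e)$. These are the only properties of the sampling that the analysis used.
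\end{proof}

\begin{lemma}
Deterministic algorithms must still follow the trail: any that computes $f'$ in at most $L$ rounds makes at least $2^n$ queries.
\end{lemma}

\begin{proof}
Suppose the algorithm makes $q<2^n$ queries. Choose $X$ at random as in Lemma \ref{lem:lower}, and answer queries to $X$ as in the ideal experiment there. If an entry of $Z_{\tau,c}$ is first queried in round $i$, give it the value $+1$ when $i\le t_0$, and the value $b_{\tau,c}$ otherwise. The answers in the first $i$ rounds depend only on $u_1,\dots,u_i$ and on the keys of schedules with $t_0<i$.

Call a query \emph{early} if it reads the trail clue of day $t$ during the first $t$ rounds, or reads $Z_{\tau,c}(p_{\tau,c}\oplus a_\tau)$ during the first $t_0$ rounds. As before, $u_t$ is uniform given the queries of the first $t$ rounds. Also, $a_\tau$ is uniform given the trail and the queries of the first $t_0$ rounds. So the probability of an early query is at most $q/2^n<1$.

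Fix an outcome with no early query, and set the unqueried entries of each $Z_{\tau,c}$ to $b_{\tau,c}$. The resulting input agrees with all the answers and passes all inspections. Its bit $X(L,u_L)$ was never read, and flipping that bit changes $f'$. So the algorithm errs on one of these two inputs.
\end{proof}

\section{Classical simulation}\label{sec:sim}

We now prove Theorem \ref{thm:sim}. Let $F$ be a total function with a $T$-query, $r$-round quantum algorithm, where we may assume $r\le T$. Write $O_x$ for one round of queries to $x$. For a state $\phi$ just before a round, the \emph{weight} of an input position is the probability that it appears when the query registers are measured. The weights in a round sum to at most the number of queries in that round.

We use the hybrid argument of \cite{BBBV97}. If $x$ and $x'$ differ on positions of total weight at most $\mu$, then
\begin{equation}\label{eq:hybrid}
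\|(O_x-O_{x'})\phi\|\le2\sqrt\mu,
\end{equation}
because the two operators agree on basis states that query none of these positions. These errors add over the rounds. The acceptance probabilities of two final states differ by at most their distance.

First, no input has more than $s=36rT$ sensitive bits. Indeed, among $s'$ sensitive bits, one has weight at most $T/s'$ summed over all rounds. By \eqref{eq:hybrid} and Cauchy--Schwarz, flipping it moves the final state by at most $2\sqrt{rT/s'}$, and this must be at least $1/3$.

\paragraph{The simulator.}
Let $A=200r^2T+1$ and $B_i=sA^{r-i}$ for $0\le i\le r$. On input $x$, the simulator computes a description of a quantum state, starting from the algorithm's state before its first round. Let $\phi_i$ be the state it holds before round $i$. It queries every position whose weight in $\phi_i$ is at least $\theta_i=1/(200r^2B_i)$. Let $z_i$ agree with $x$ on all positions queried so far and be $0$ elsewhere. The simulator applies $O_{z_i}$ to $\phi_i$, followed by the algorithm's next unitary. After round $r$, it outputs the more likely answer of its final state.

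Round $i$ makes at most $T/\theta_i=B_{i-1}-B_i$ queries. So there are at most $B_i-s$ queries after round $i$, and at most $B_0=T^{O(r)}$ in all.

\paragraph{Correctness.}
Call an input $w$ \emph{sparse} if it agrees with $x$ on all queried positions and has at most $s$ ones elsewhere. A sparse $w$ differs from $z_i$ in at most $(B_i-s)+s=B_i$ positions. None of these was queried by round $i$, so each has weight less than $\theta_i$ in $\phi_i$. By \eqref{eq:hybrid}, the simulator's final state is within distance $\sum_{i=1}^r2\sqrt{B_i\theta_i}<1/7$ of the true final state on $w$. Since $2/3-1/7>1/2$, the simulator's output equals $F(w)$ for every sparse $w$, including $z_r$.

Suppose that $F(x)\ne F(z_r)$. The input $x$ is obtained from $z_r$ by changing some unqueried zeros to ones. Take a minimal subset of these changes that alters the value of $F$, and let $w$ be the result. By minimality, every changed bit is sensitive at $w$, so there are at most $s$ of them. Then $w$ is sparse and $F(w)\neq F(z_r)$, a contradiction. This proves Theorem \ref{thm:sim}.

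\subsection*{Related work}

The closest earlier separations are the cheat-sheet constructions of \cite{CGV25}, which also include a polynomial gap between two-round quantum and randomized query complexity. For a single round, Montanaro \cite{Mon10} showed that the quantum advantage on total functions is at most a constant factor.

Several ingredients above are borrowed. Total functions whose $1$-inputs let a randomized algorithm narrow down the possible certificates by sampling, and then verify one, appear in \cite{ABB+17} and \cite{BK26}. Hiding a shift from classical algorithms while exposing it to Fourier sampling is Simon's idea \cite{Sim97}. Lemma \ref{lem:lower} combines his collision argument with the usual lower bound for parallel pointer chasing. Lemma \ref{lem:hash} adapts the random coding argument for list decoding \cite{Eli91}. Lemma \ref{lem:cover} is a simple case of the interval-chain stabbing problem studied in \cite{AKN+08}. Section \ref{sec:sim} combines the query weights of \cite{BBBV97} with Nisan's bound on minimal sensitive blocks \cite{Nis91}.

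\end{document}
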